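\documentclass[]{amsart}
\usepackage{amssymb}

\def\bn{\mathbb{N}}
\def\br{\mathbb{R}}
\def\h{\mathcal{H}}
\def\k{\mathcal{K}}
\def\cc{\mathfrak{c}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\bo}[1]{{\rm B}(#1)}
\newcommand{\wc}[1]{{\rm W}(#1)}
\newcommand{\e}[1]{{\rm E}(#1)}
\newcommand{\ue}[1]{\overline{{\rm E}(#1)}}
\newcommand{\hg}{\otimes_h}
\newcommand{\loc}[1]{\|#1\|_{\rm loc}}
\newcommand{\dist}{{\rm dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[]{Simple C$^*$-algebras with few operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the continuum hypothesis or Martin's axiom, every factor of type II$_1$ with separable predual contains a weak* dense simple C$^*$-algebra on which each bounded linear operator is, in a unique way, the sum of a uniform limit of elementary operators and a weakly compact operator.
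\end{abstract}

\maketitle

\section{Introduction and the main result}

Let $A$ be a unital C$^*$-algebra, $\bo{A}$ the algebra of all bounded linear operators on the Banach space $A$, and $\wc{A}$ the ideal of weakly compact ones. A tensor $u=\sum_{i=1}^ma_i\otimes b_i\in A\otimes A$ determines the {\em elementary operator}
\begin{equation}\label{11}\mu(u)(x)=\sum_i a_ixb_i\ \ (x\in A).\end{equation}
We write $\e{A}$ for the algebra of these operators and $\ue{A}$ for its norm closure. The Haagerup tensor product $A\hg A$ consists of the series $u=\sum_{i=1}^{\infty}a_i\otimes b_i$ for which $\sum a_ia_i^*$ and $\sum b_i^*b_i$ converge in norm, and (\ref{11}) defines a contraction $\mu:A\hg A\to\ue{A}$.

If $A$ is simple, every bounded operator on $A$ is a pointwise limit of elementary operators \cite{M1}. Uniform approximation is much more restrictive. Magajna \cite{M2} proved that for separable $A$ the algebra $\ue{A}$ contains all completely bounded ideal preserving maps only when $A$ is a finite direct sum of homogeneous algebras, and he left the nonseparable case open. We show that on a nonseparable simple C$^*$-algebra the elementary operators can account for {\em all} bounded operators, up to a weakly compact summand. We use the following hypothesis, where $\cc=2^{\aleph_0}$.

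\medskip
(H) {\em The real line is not a union of fewer than $\cc$ nowhere dense sets.}
\medskip

This is the equality ${\rm cov}(\mathcal{M})=\cc$. It follows from the continuum hypothesis and from Martin's axiom, and it implies the same statement for every nonempty Polish space \cite{BJ}.

\begin{theorem}\label{th11}
Assume {\rm (H)}. Let $M$ be a factor of type {\rm II}$_1$ with separable predual and $C_0\subseteq M$ a separable C$^*$-subalgebra. There exists a simple, unital, weak* dense C$^*$-subalgebra $A$ of $M$, containing $C_0$, such that
$$\bo{A}=\ue{A}\oplus\wc{A}.$$
More precisely, each $T\in\bo{A}$ is of the form
$$T(x)=\sum_{i=1}^{\infty}a_ixb_i+W(x)\ \ (x\in A)$$
for unique $u=\sum a_i\otimes b_i\in A\hg A$ and $W\in\wc{A}$, and $\|u\|_h=\dist(T,\wc{A})$. Moreover, there is a family $(A_s)_{s\in\br}$ of such algebras for which every bounded operator $A_s\to A_t$ with $s\ne t$ is weakly compact.
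\end{theorem}

Thus $\bo{A}/\wc{A}$ is isometrically isomorphic to $A\hg A$ with the product $(a\otimes b)(c\otimes d)=ac\otimes db$. No complete boundedness of $T$ is assumed. Since the theorem describes all operators, it has consequences both for the C$^*$-algebra and for its underlying Banach space.

\begin{corollary}\label{co12}
Let $A$ be as in Theorem \ref{th11}.

{\rm (i)} Every nonzero $*$-endomorphism of $A$ is an inner automorphism, and $A$ has no nonzero $*$-anti-endomorphisms.

{\rm (ii)} The Banach spaces $A^m$ and $A^n$ are isomorphic only if $m=n$. In particular $A$ is not isomorphic to its square, and the simple C$^*$-algebras ${\rm M}_n(A)$ are pairwise nonisomorphic as Banach spaces.
\end{corollary}

Banach spaces on which every operator is a small perturbation of a scalar were constructed by Shelah \cite{Sh}, Gowers and Maurey \cite{GM}, and Argyros and Haydon \cite{AH}. On a C$^*$-algebra the multiplications have to take the place of the scalars. The closest earlier result is due to Koszmider \cite{Ko}. Under the continuum hypothesis he found an infinite compact space $K$ such that every operator on $C(K)$ is a multiplication plus a weakly compact operator; Plebanek \cite{Pl} then obtained such a space in ZFC. Theorem \ref{th11} is the counterpart of this result for simple algebras. Noncommutative C$^*$-algebras with few irreducible representations, few automorphisms or few multipliers were constructed in \cite{AW}, \cite{FH} (both under Jensen's diamond) and \cite{GK}, but those constructions do not describe arbitrary linear operators. For other work on uniform limits of elementary operators see \cite{GT} and the references there. Corollary \ref{co12}(ii) contrasts with Kirchberg's theorem \cite{Ki} that all separable nuclear C$^*$-algebras which are not of type I are isomorphic as Banach spaces.

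No infinite dimensional separable unital C$^*$-algebra $A$ satisfies $\bo{A}=\ue{A}+\wc{A}$. Indeed, $A$ contains a copy of $c_0$, which is complemented by Sobczyk's theorem. Each subset of $\bn$ therefore gives a coordinate projection on $A$. A weakly compact operator maps the basis of $c_0$ to a norm null sequence, so two subsets with infinite symmetric difference give projections at distance at least $1$ modulo $\wc{A}$. Thus $\bo{A}/\wc{A}$ is nonseparable, while $\ue{A}$ is separable. We also point out that the summand $\wc{A}$ in Theorem \ref{th11} cannot be omitted, so our algebras do not satisfy the exact inclusion studied in \cite{M2}.

We construct $A$ by adjoining generic elements of $M$ one at a time, while keeping certain other elements at a fixed distance from the algebra. This scheme of adding and forbidding elements, and the use of almost disjoint sets in Section 4, go back to Haydon \cite{Ha} and Koszmider \cite{Ko}. In the commutative case multiplications are recognized by the fact that they do not enlarge supports, and this test is not available for elementary operators. Instead we arrange, in Section 3, that the normal part of any operator on $A$ must be close to a noncommutative polynomial on some strongly open subset of the unit ball of $M$. In Section 2 we prove that a linear map with this property is close to a single elementary operator on all small corners of $M$, with an estimate independent of the degree of the polynomial. In Section 4 we show that the singular part of an operator is weakly compact, which completes the proof. The hypothesis (H) enters only through Lemma \ref{le33}.

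We shall need Haagerup's theorem (see \cite{Sm}, \cite[Section 5.4]{AM}): if $C\subseteq\bo{\h}$ is a C$^*$-algebra and $u\in C\hg C$, then $\|u\|_h$ is the completely bounded norm of the map (\ref{11}) on $\bo{\h}$. With this at hand we can deduce the corollary at once.

\begin{proof}[Proof of Corollary \ref{co12}]
(i) A nonzero $*$-endomorphism or $*$-anti-endomorphism $\theta$ of the simple algebra $A$ is isometric, hence not weakly compact. So the associated tensor $u=\sum a_i\otimes b_i$ is not $0$. For $\rho\in A^*$ put $v_{\rho}=\sum\rho(b_i)a_i\in A$. Some $v_{\rho}$ is nonzero, for otherwise, in a faithful representation, the normal map (\ref{11}) would vanish on all operators of rank one, and $u$ would be $0$.

Suppose that $\theta(ax)=\theta(a)\theta(x)$. The uniqueness in Theorem \ref{th11} gives $\sum a_ia\otimes b_i=\sum\theta(a)a_i\otimes b_i$, hence $v_{\rho}a=\theta(a)v_{\rho}$ for all $a\in A$. Then $v_{\rho}^*v_{\rho}$ is central, hence a scalar. Since $M$ is finite, a nonzero $v_{\rho}$ is a multiple of a unitary, and this unitary implements $\theta$.

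Suppose that $\theta(ax)=\theta(x)\theta(a)$. Then $\sum a_ia\otimes b_i=\sum a_i\otimes b_i\theta(a)$, so $v_{\rho}a=v_{\rho(\,\cdot\,\theta(a))}$. The map $\rho\mapsto v_{\rho}$ is compact, being a norm limit of finite rank maps. So left multiplication by each $v_{\rho}$ is a compact operator on $A$. The elements with this property form a proper closed two-sided ideal, hence all $v_{\rho}$ vanish, a contradiction.

(ii) Let $\tau$ be the tracial state of $M$. The formula ${\rm tr}(\mu(u)+W)=(\tau\otimes\tau)(u)$ defines a tracial functional on $\bo{A}$ with value $1$ at the identity. Extend it to square matrices over $\bo{A}$ by summing over the diagonal. An isomorphism $S:A^m\to A^n$ is a matrix over $\bo{A}$, and $m={\rm tr}(S^{-1}S)={\rm tr}(SS^{-1})=n$.
\end{proof}

From now on $M$ is a fixed factor of type II$_1$ with separable predual $M_*$ and tracial state $\tau$. Its closed unit ball $M_1$ always carries the topology of the norm $\|x\|_2=\tau(x^*x)^{1/2}$, in which it is a Polish space. Distances denoted by $\dist$ refer to the operator norm. A {\em polynomial over} a unital C$^*$-subalgebra $C\subseteq M$ is a finite sum $P$ of monomials $c_0X_1c_1\cdots X_kc_k$, where $k\geq0$, $c_i\in C$, and each $X_i$ is one of the symbols $X,X^*$. The map $x\mapsto P(x)$ is continuous from $M_1$ to $M$ with the weak* topology. If $\sigma:C\to\bo{\h}$ is a representation and $x\in\bo{\h}$, then $P^{\sigma}(x)$ is obtained by substituting $\sigma(c_i)$ for $c_i$ and $x$ for $X$. All representations are unital, and $\bn=\{0,1,2,\ldots\}$.

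\section{A reduction from polynomials to elementary operators}

The first lemma says that arbitrary representations of the coefficients and of the variable can be imitated in small corners of $M$.

\begin{lemma}\label{le21}
Let $P$ be a polynomial over a separable unital C$^*$-subalgebra $C\subseteq M$ and $\sigma$ a representation of $C$ on a separable Hilbert space $\h$. Let $x_1,\ldots,x_r\in\bo{\h}$ be contractions, $\xi\in\h$ a unit vector and $\delta>0$. Then there exist a projection $e\in M$ with $\tau(e)<\delta$ and a linear contraction $\theta:\bo{\h}\to eMe$ such that
$$\Big\|\sum_j\lambda_jP(\theta(x_j)+b)\Big\|\geq\Big\|\sum_j\lambda_jP^{\sigma}(x_j)\xi\Big\|-\delta\sum_j|\lambda_j|$$
for all scalars $\lambda_j$ and all contractions $b\in(1-e)M(1-e)$.
\end{lemma}

\begin{proof}
Let $\pi:M\to\bo{\k}$ be an irreducible representation of the C$^*$-algebra $M$. Since $M$ is simple, unital and infinite dimensional, $\pi$ is faithful and $\pi(M)$ contains no nonzero compact operators. The restriction of $\pi|C$ to a suitable separable reducing subspace has the same two properties. By Voiculescu's theorem \cite{Vo} there are therefore isometries $V:\h\to\k$ for which
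$$\gamma:=\max\{\|\pi(c)V-V\sigma(c)\|:\ c\ \mbox{is a coefficient of}\ P\}$$
is as small as we please. Fix such a $V$.

Let $\h_0$ be the finite dimensional space spanned by $\xi$ and all vectors which arise when the monomials of $P^{\sigma}(x_j)$ are applied to $\xi$ one factor at a time. Let $p_0$ be the projection onto $\h_0$. Choose a projection $e_0\in M$ with $0<\tau(e_0)<\delta$. As $\pi(e_0)$ has infinite rank, the Kadison transitivity theorem \cite[5.4.3, 5.4.5]{KR} provides a unitary $w\in M$ with $\pi(w)V\h_0\subseteq\pi(e_0)\k$. Put $e=w^*e_0w$, so that $\pi(e)$ is the identity on $V\h_0$.

Let $D$ be the C$^*$-algebra of all $m\in eMe$ such that $V\h_0$ reduces $\pi(m)$. By the transitivity theorem for self-adjoint elements, the $*$-homomorphism $D\to\bo{\h_0}$, $m\mapsto V^*\pi(m)V|\h_0$, is surjective. Its range is a matrix algebra, so it has a contractive linear right inverse \cite{CE}. Let $\theta(x)$ be the image of $p_0x|\h_0$ under this right inverse.

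Each $y_j=\theta(x_j)+b$ is a contraction, and for $\zeta\in\h_0$ we have
$$\pi(y_j)V\zeta=Vp_0x_j\zeta,\ \ \ \pi(y_j^*)V\zeta=Vp_0x_j^*\zeta.$$
Applying the factors of a monomial successively and using the definition of $\h_0$, we find that
$$\|\pi(P(y_j))V\xi-VP^{\sigma}(x_j)\xi\|\leq\kappa\gamma,$$
where $\kappa$ depends only on $P$. The lemma follows if $V$ was chosen so that $\kappa\gamma<\delta$.
\end{proof}

For a bounded linear map $L:M\to M$ define the seminorm
$$\loc{L}=\lim_{\delta\to0}\ \sup\{\|L(y)\|:\ y\in eM_1e,\ e\in M\ \mbox{a projection},\ \tau(e)<\delta\}.$$
For $u\in M\hg M$ we regard $\mu(u)$ as a map on $M$. It is normal, that is, weak* continuous.

\begin{lemma}\label{le22}
$\loc{\mu(u)}=\|u\|_h$ for each $u\in M\hg M$.
\end{lemma}

\begin{proof}
Clearly $\loc{\mu(u)}\leq\|u\|_h$, so we may assume that $u=\sum a_i\otimes b_i$ is a finite sum. Let $C$ be the unital C$^*$-algebra generated by the $a_i$ and $b_i$, and $\sigma$ a faithful representation of $C$ of infinite multiplicity on a separable space. By Haagerup's theorem $\|u\|_h$ is the supremum of $\|\sum\sigma(a_i)x\sigma(b_i)\xi\|$ over all contractions $x$ and unit vectors $\xi$. Now apply Lemma \ref{le21} with $P=\sum a_iXb_i$, $r=1$ and $b=0$.
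\end{proof}

It is essential that the constant in the next lemma does not depend on $P$.

\begin{lemma}\label{le23}
Let $P$ be a polynomial over a separable unital C$^*$-algebra $C\subseteq M$ and $\varepsilon>0$. Suppose that for each representation $\sigma$ of $C$ on a separable space $\h$ we have
\begin{equation}\label{21}\Big\|\sum_j\lambda_jP^{\sigma}(x_j)\Big\|\leq\varepsilon\sum_j|\lambda_j|\end{equation}
whenever $x_1,\ldots,x_r\in\bo{\h}$ are contractions, $\sum\lambda_jx_j=0$ and $\sum\lambda_j=0$. Then there exists $u\in C\otimes C$ such that
$$\|P(x)-P(0)-\mu(u)(x)\|\leq8\varepsilon\ \ (x\in M_1).$$
\end{lemma}

\begin{proof}
Regard polynomials as elements of the universal C$^*$-algebra $F$ generated by a unital copy of $C$ and a contraction $X$. The norm of a polynomial in $F$ is the supremum of the norms of its values over all $\sigma$ as above and all contractions $x$. We omit the superscript $\sigma$.

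Let $Q$ be the sum of those monomials of $P$ in which $X$ occurs exactly once more than $X^*$. If $N>\deg P+1$, then
$$Q(x)=\frac{1}{N}\sum_{\zeta^N=1}\overline{\zeta}P(\zeta x).$$
Applying (\ref{21}) to the relation $x-0-N^{-1}\sum\overline{\zeta}(\zeta x)=0$, in which the coefficients $1$, $-1$, $-\overline{\zeta}/N$ add up to $0$, we get
\begin{equation}\label{22}\|P-P(0)-Q\|_F\leq3\varepsilon.\end{equation}
Since $\sum\overline{\zeta}=0$, it also follows from (\ref{21}) that for contractions $x_j$
\begin{equation}\label{23}\Big\|\sum_j\lambda_jQ(x_j)\Big\|\leq\varepsilon\sum_j|\lambda_j|\ \ \mbox{whenever}\ \sum_j\lambda_jx_j=0,\end{equation}
with no condition on $\sum\lambda_j$.

Let $R$ be the sum of those monomials of $Q$ in which $X$ and $X^*$ alternate. They have the form $c_0Xc_1X^*c_2\cdots Xc_k$. Let $e_{ij}$ be the $2\times2$ matrix units. In the representation $\sigma\otimes1_2$ we have
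$$Q(x\otimes e_{12})=R(x)\otimes e_{12},\ \ \ Q(x\otimes e_{21})=R(x)\otimes e_{21},$$
$$Q(x\otimes(e_{12}+e_{21}))=Q(x)\otimes(e_{12}+e_{21}),$$
the last because each monomial of $Q$ has odd degree. The first identity shows that (\ref{23}) holds also for $R$. All three identities, together with (\ref{23}), give
\begin{equation}\label{24}\|Q-R\|_F\leq3\varepsilon.\end{equation}
Since the symbols in $R$ alternate, we also have
\begin{equation}\label{25}R(vxw)=vR(x)w\ \ \mbox{for all unitaries}\ v,w\in\sigma(C)^{\prime}.\end{equation}

Let $\rho\in F^*$ be a functional of norm $1$ which annihilates $Y:={\rm span}\,CXC$. There are a representation of $F$ on a separable space, given by a pair $(\sigma,x)$, and unit vectors $\xi,\eta$ such that $\rho(S)=\inner{S(x)\xi}{\eta}$ for all polynomials $S$. Let $p,q\in\sigma(C)^{\prime}$ be the projections onto $[\sigma(C)\eta]$ and $[\sigma(C)\xi]$, respectively. The condition $\rho(Y)=0$ means that $pxq=0$. So the unitaries $v=2p-1$ and $w=2q-1$ satisfy
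$$x+vx+xw+vxw=4pxq=0.$$
By (\ref{23}) for $R$ and by (\ref{25}) we have $\|4pR(x)q\|\leq4\varepsilon$, hence $|\rho(R)|\leq\varepsilon$. By the Hahn--Banach theorem the distance from $R$ to $Y$ is at most $\varepsilon$. Choose $\sum a_iXb_i\in Y$ within $2\varepsilon$ of $R$. By (\ref{22}) and (\ref{24}) the tensor $u=\sum a_i\otimes b_i$ has the required property.
\end{proof}

\begin{lemma}\label{le24}
Let $L:M\to M$ be a bounded linear map, $P$ a polynomial over a unital C$^*$-subalgebra $C\subseteq M$, $k\in M$ and $\varepsilon>0$. Suppose that
$$\|L(x)-P(x)-k\|\leq\varepsilon$$
for all $x$ in a nonempty open set $U\subseteq M_1$. Then there exists $u\in C\otimes C$ with $\loc{L-\mu(u)}\leq9\varepsilon$. If $P$ is constant, we may take $u=0$.
\end{lemma}

\begin{proof}
We may assume that $C$ is separable. Fix $x_0\in U$ and put $b_e=(1-e)x_0(1-e)$ for each projection $e\in M$. If $y\in eM_1e$, then $y+b_e\in M_1$ and $\|y+b_e-x_0\|_2\leq3\tau(e)^{1/2}$. Hence there is $\delta_0>0$ such that
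\begin{equation}\label{26}eM_1e+b_e\subseteq U\ \ \mbox{if}\ \tau(e)<\delta_0.\end{equation}

We verify (\ref{21}). Let $\sigma$, $x_j$ and $\lambda_j$ be as there, let $\xi$ be a unit vector and $0<\delta<\delta_0$, and take $e$ and $\theta$ from Lemma \ref{le21}. The elements $y_j=\theta(x_j)+b_e$ belong to $U$ and satisfy $\sum\lambda_jy_j=0$. Therefore
$$\Big\|\sum\lambda_jP(y_j)\Big\|=\Big\|\sum\lambda_j\big(P(y_j)+k-L(y_j)\big)\Big\|\leq\varepsilon\sum|\lambda_j|.$$
Since $\xi$ and $\delta$ are arbitrary, Lemma \ref{le21} yields (\ref{21}).

Let $u$ be given by Lemma \ref{le23}, with $u=0$ if $P$ is constant. Then
$$\|(L-\mu(u))(x)-P(0)-k\|\leq9\varepsilon\ \ (x\in U).$$
If $\tau(e)<\delta_0$ and $y\in eM_1e$, then by (\ref{26}) this applies to $x=b_e+y$ and to $x=b_e-y$. Subtracting, we obtain $\|(L-\mu(u))(y)\|\leq9\varepsilon$.
\end{proof}

\section{The construction of the algebras}

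Enlarging $C_0$, we assume from now on that it is weak* dense in $M$ and contains a unital copy of the CAR algebra. Let $C$ be a C$^*$-algebra with $C_0\subseteq C\subseteq M$. A continuous map $g$ from a nonempty Polish space $Z$ into $M_1$ will be called {\em admissible for $C$} if, for each nonempty open set $U\subseteq Z$ and each polynomial $P$ over $C$, the weak* closure of $\{P(g(z)):z\in U\}$ intersects $C$. This is obviously the case if $g^{-1}(C)$ is dense in $Z$.

\begin{lemma}\label{le31}
Suppose that $C$ has a norm dense subset of cardinality less than $\cc$, that $g:Z\to M_1$ is admissible for $C$, and that $N\subseteq M$ has cardinality less than $\cc$. Then for all $z$ outside a union of fewer than $\cc$ nowhere dense subsets of $Z$ we have
$$\dist(m,C^*(C,g(z)))=\dist(m,C)\ \ (m\in N).$$
\end{lemma}

\begin{proof}
Let $m\in N$, let $r<\dist(m,C)$ be rational, and let $P$ be a polynomial with coefficients in the given dense subset. Since norm closed balls are weak* closed, the set $\{z:\|P(g(z))-m\|\leq r\}$ is closed. If it had an interior point, admissibility would provide an element of $C$ within $r$ of $m$. So it is nowhere dense. There are fewer than $\cc$ such sets, and a point outside all of them has the stated property.
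\end{proof}

The next lemma will be used to make the algebras simple. We call an element of a C$^*$-algebra {\em full} if it belongs to no proper closed two-sided ideal. Two facts about freeness are needed. By Popa's theorem \cite{Po}, the tracial ultrapower $M^{\omega}$ along a free ultrafilter $\omega$ on $\bn$ contains a Haar unitary which is free from $M$. Secondly, if $e$ and $q$ are free projections with $\tau(e)>\tau(q)$, then $qeq\geq cq$ for some $c>0$. Indeed, by \cite[3.6.7]{VDN}, with $\alpha=\tau(q)$ and $\beta=\tau(e)$, the distribution of $qeq$ has an atom of mass $1-\alpha$ at $0$ and no other mass below $(\sqrt{\beta(1-\alpha)}-\sqrt{\alpha(1-\beta)})^2$.

\begin{lemma}\label{le32}
For each nonzero positive $y\in C$ there exists a map $g:Z\to M_1$, admissible for $C$, such that $y$ is full in $C^*(C,g(z))$ for every $z\in Z$.
\end{lemma}

\begin{proof}
Assume that $\|y\|=1$. Let $p$ and $p_1$ be the spectral projections of $y$ for the intervals $(1/3,1]$ and $[2/3,1]$, and let $d\in C$ be a continuous function of $y$ with $p_1\leq d\leq p$. Choose a nonzero projection $q$ in the CAR algebra with $2\tau(q)<\tau(p_1)$. The set
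$$Z=\{v\in M:\ v^*v=q,\ pv=v\}$$
is nonempty and closed in $M_1$. Let $g$ be its inclusion into $M_1$. If $v\in Z$, then $v^*yv\geq q/3$. Since $q$ is full in the CAR algebra, $y$ is full in $C^*(C,v)$.

To prove admissibility, let $U$ be a neighborhood of a point $v_0$ in $Z$, and let $0<\delta<1$. The projection $p$ is a strong limit of continuous functions of $y$ lying between $0$ and $p$. So by the Kaplansky density theorem there is a contraction $a\in C$ with $a=paq$ and $\|a-v_0\|_2<\delta$. The range projection $l$ of $a$ has trace at most $\tau(q)$, hence $e:=p_1\wedge(1-l)$ satisfies
$$\tau(e)>\tau(q),\ \ \ ea=0,\ \ \ ed=e.$$
Let $w\in M^{\omega}$ be a Haar unitary free from $M$, and put $x=a+\delta dwq$. Then $x=pxq$ and
$$x^*x\geq x^*ex=\delta^2qw^*ewq.$$
The projections $w^*ew$ and $q$ are free, so $|x|$ is invertible in $qM^{\omega}q$. With the inverse taken in this corner, the element $v=x|x|^{-1}$ belongs to $C^*(C,w)$ and satisfies $v^*v=q$ and $pv=v$. Moreover
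$$\|v-x\|_2=\|q-|x|\|_2\leq\|q-x^*x\|_2\leq3\|x-v_0\|_2,$$
so that $\|v-v_0\|_2\leq4\|x-v_0\|_2<8\delta$.

Represent $v$ by a bounded sequence $(m_n)$ in $pMq$. Since $\tau(q)\leq\tau(p)$, the partial isometry in the polar decomposition of $m_n$ extends to some $v_n\in Z$. Then $\|v_n-m_n\|_2=\|q-|m_n|\|_2$ tends to $0$ along $\omega$, so $(v_n)$ also represents $v$. If $\delta$ was chosen small enough, $v_n\in U$ for all $n$ in some member of $\omega$. For each polynomial $P$ over $C$ the weak* limit of $P(v_n)$ along $\omega$ is $E(P(v))$, where $E:M^{\omega}\to M$ is the trace preserving conditional expectation.

It remains to note that $E$ maps $C^*(C,w)$ into $C$. This algebra is the closed span of $C$ and of the words $c_0w^{k_1}c_1\cdots w^{k_r}c_r$ with $r\geq1$, $k_i\ne0$, $c_i\in C$, and $\tau(c_i)=0$ for $0<i<r$. By freeness $E$ annihilates all these words.
\end{proof}

\begin{lemma}\label{le33}
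Assume {\rm (H)}. There exist simple C$^*$-algebras $A_s$ $(s\in\br)$, with $C_0\subseteq A_s\subseteq M$, which have the following property. Let $s,t\in\br$, let $Z$ be $M_1$ or $\bn^{\bn}$, let $g:Z\to M_1$ be continuous and $f:Z\to M$ weak* continuous, let $K\subseteq M$ be nonempty and countable, and let $\varepsilon>0$. If $g^{-1}(A_s)$ is dense in $Z$, then at least one of the following holds.

{\rm (a)} There exist a nonempty open set $U\subseteq Z$, an element $k\in K$ and a polynomial $P$ over $A_t$, constant if $s\ne t$, such that
\begin{equation}\label{31}\|f(z)-P(g(z))-k\|\leq\varepsilon\end{equation}
for all $z\in U$.

{\rm (b)} There exists $z\in Z$ such that $g(z)\in A_s$ and $\dist(f(z),A_t+K)\geq\varepsilon$.
\end{lemma}

\begin{proof}
By a {\em task} we mean either a tuple $(s,t,Z,g,f,K,\varepsilon)$ as in the statement, without the density condition, or a pair $(s,y)$ with $s\in\br$ and $y$ a nonzero positive element of $M$. The set $M$ has cardinality $\cc$, and $f$ and $g$ are determined by their values on a countable set. So there are $\cc$ tasks. List them in a sequence of length $\cc$ in which each task occurs cofinally often.

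For $\alpha<\cc$ we construct C$^*$-algebras $A_s^{\alpha}\subseteq M$ and sets $N^{\alpha}\subseteq M$, all increasing with $\alpha$. The density character of each $A_s^{\alpha}$ and the cardinality of $N^{\alpha}$ will be at most $|\alpha|+\aleph_0$, and we shall have
\begin{equation}\label{32}\dist(m,A_s^{\beta})=\dist(m,A_s^{\alpha})\ \ (s\in\br,\ m\in N^{\alpha},\ \beta\geq\alpha).\end{equation}
Start with $A_s^0=C_0$ and $N^0=\emptyset$. At limit ordinals take the norm closures of the unions of the algebras and the union of the sets; this preserves (\ref{32}). In passing from $\alpha$ to $\alpha+1$ we change nothing, except in the following two cases.

Suppose that the $\alpha$-th task is $(s,y)$ and that $y\in A_s^{\alpha}$. Take $g$ from Lemma \ref{le32} for $C=A_s^{\alpha}$. By (H) there is a point $z$ satisfying the conclusion of Lemma \ref{le31} for $N=N^{\alpha}$. Put $A_s^{\alpha+1}=C^*(A_s^{\alpha},g(z))$.

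Suppose that the $\alpha$-th task is $(s,t,Z,g,f,K,\varepsilon)$, that $g^{-1}(A_s^{\alpha})$ is dense, and that (a) fails with $A_t^{\alpha}$ in place of $A_t$. Fix a dense subset of $A_t^{\alpha}$ of cardinality less than $\cc$. For each $k\in K$ and each polynomial $P$ with coefficients in this subset, constant if $s\ne t$, the set of all $z$ satisfying (\ref{31}) is closed and nowhere dense. By (H) we can choose $z$ outside all these sets so that the conclusion of Lemma \ref{le31} also holds for $C=A_s^{\alpha}$ and $N=N^{\alpha}$. Put
$$A_s^{\alpha+1}=C^*(A_s^{\alpha},g(z)),\ \ \ N^{\alpha+1}=N^{\alpha}\cup\{f(z)-k:\ k\in K\}.$$
Whether or not $s=t$, the elements $P(g(z))$ just considered are dense in $A_t^{\alpha+1}$. Hence
\begin{equation}\label{33}\dist(f(z)-k,A_t^{\alpha+1})\geq\varepsilon\ \ (k\in K).\end{equation}
In both cases (\ref{32}) is preserved.

Let $A_s=\bigcup_{\alpha<\cc}A_s^{\alpha}$. Since $\cc$ has uncountable cofinality, each countable subset of $A_s$ is contained in some $A_s^{\alpha}$. In particular $A_s$ is norm closed. By the first case each nonzero positive element of $A_s$ is full, so $A_s$ is simple. Finally, consider a task for which $g^{-1}(A_s)$ is dense and (a) fails. The set $g^{-1}(A_s)$ has a countable dense subset, so $g^{-1}(A_s^{\alpha})$ is dense for all large $\alpha$. The second case therefore applies to this task at some stage, and (b) follows from (\ref{33}) and (\ref{32}).
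\end{proof}

\section{A reduction to normal operators}

We shall use Pfitzner's theorem \cite{Pf} in the following form, obtained from the original one by Gantmacher's theorem and by passing to positive and negative parts. {\em A bounded operator $S$ from a C$^*$-algebra into a Banach space is weakly compact if and only if $\|S(x_n)\|\to0$ for each sequence $(x_n)$ of mutually orthogonal positive contractions.}

Let $(A_s)$ be the family from Lemma \ref{le33}. Fix $s,t\in\br$, write $A=A_s$, and let $T:A\to A_t$ be a bounded linear operator. Since $A$ is weak* dense in $M$, there is a central projection $c\in A^{**}$ such that the inclusion $A\subseteq M$ induces an isomorphism of $cA^{**}$ onto $M$. Each $\phi\in A^*$ is the sum of its normal part $c\phi$, which we regard as an element of $M_*$, and its singular part $(1-c)\phi$. Let $T_0:M\to M$ be the adjoint of the map $\psi\mapsto c(\psi\circ T)$ on $M_*$, and put
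$$T_1=T-T_0|A:A\to M.$$
Then $T_0$ is normal, $\|T_0\|\leq\|T\|$, and $\psi\circ T_1=(1-c)(\psi\circ T)$ for $\psi\in M_*$.

\begin{lemma}\label{le41}
The operator $T_1$ is weakly compact and has norm separable range.
\end{lemma}

\begin{proof}
Suppose that $T_1$ is not weakly compact. Then there are mutually orthogonal positive contractions $x_n\in A$ and $\varepsilon>0$ such that
\begin{equation}\label{41}\|T_1(x_n)\|>2\varepsilon\ \ (n\in\bn).\end{equation}

The projection $1-c$ is a weak* limit in $A^{**}$ of positive contractions $d\in A$. Along such a net $\tau(d)\to0$ and $\psi(T_1(x_n^{1/2}dx_n^{1/2}))\to\psi(T_1(x_n))$ for all $n$ and all $\psi\in M_*$. As $M_*$ is separable, there is a sequence $(d_k)_{k\geq1}$ of positive contractions in $A$ with the same two properties. Put
$$x_{n,0}=0,\ \ \ x_{n,k}=x_n^{1/2}d_kx_n^{1/2}\ \ (k\geq1).$$
For fixed $n$ we have $\|x_{n,k}\|_2\to0$, hence $T_0(x_{n,k})\to0$ weak*. Thus
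\begin{equation}\label{42}\|x_{n,k}\|_2\to0\ \ \mbox{and}\ \ T(x_{n,k})\to T_1(x_n)\ \mbox{weak*}\ \ (k\to\infty).\end{equation}
Elements $x_{n,k}$ with different $n$ are orthogonal positive contractions. So every finite sum $\sum_n\lambda_nx_{n,k_n}$ with $|\lambda_n|\leq1$ is a contraction, and consequently
\begin{equation}\label{43}\sum_n\sup_k|\psi(T(x_{n,k}))|\leq\|T\|\|\psi\|\ \ (\psi\in M_*).\end{equation}

For an infinite set $B\subseteq\bn$ consider the space $Z=\bn^B$, which we identify with $\bn^{\bn}$, and the maps
$$g_B(z)=\sum_{n\in B}x_{n,z(n)},\ \ \ f_B(z)=\sum_{n\in B}T(x_{n,z(n)}).$$
The first series converges in $\|\cdot\|_2$ uniformly in $z$, since the traces of the support projections of the $x_n$ are summable. So $g_B:Z\to M_1$ is continuous. It maps the dense set of finitely supported points into $A$. By (\ref{43}) the second series converges weak* and $f_B$ is weak* continuous. Apply Lemma \ref{le33} to these maps with $K=\{0\}$.

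Assume that (a) holds, with $U$ and $P$. Choose a finitely supported $z_0\in U$. If $n\in B$ is large, then $z_0(n)=0$ and $U$ contains each of the points $z_k$ obtained from $z_0$ by changing the $n$-th coordinate to $k$. By (\ref{42}),
$$f_B(z_k)-P(g_B(z_k))\longrightarrow f_B(z_0)-P(g_B(z_0))+T_1(x_n)$$
in the weak* topology. Hence $\|T_1(x_n)\|\leq2\varepsilon$, contrary to (\ref{41}). So (b) holds: for each infinite $B$ there is a point $z_B\in\bn^B$ such that
\begin{equation}\label{44}a_B:=g_B(z_B)\in A\ \ \mbox{and}\ \ y_B:=f_B(z_B)\notin A_t.\end{equation}

Let $\mathcal{B}$ be an uncountable family of infinite subsets of $\bn$, any two of which have finite intersection. The tails
$$a_{B,N}=a_B-\sum_{n\in B,\,n\leq N}x_{n,z_B(n)}$$
belong to $A$, and $T(a_{B,N})\to T(a_B)-y_B$ weak* as $N\to\infty$. If $B_1,\ldots,B_r\in\mathcal{B}$ are distinct and $N$ is large, the elements $a_{B_j,N}$ are mutually orthogonal positive contractions. As in (\ref{43}), it follows in the limit that
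$$\sum_{j=1}^r|\psi(T(a_{B_j})-y_{B_j})|\leq\|T\|\|\psi\|\ \ (\psi\in M_*).$$
Thus each $\psi\in M_*$ annihilates $T(a_B)-y_B$ for all but countably many $B\in\mathcal{B}$. Since $M_*$ is separable, $y_B=T(a_B)\in A_t$ for some $B\in\mathcal{B}$. This contradicts (\ref{44}), so $T_1$ is weakly compact.

Finally, countably many functionals separate the points of $M$. So every weakly compact subset of $M$ is weakly metrizable, hence weakly separable, hence norm separable.
\end{proof}

\begin{lemma}\label{le42}
There exists $u\in A_t\hg A_t$, equal to $0$ if $s\ne t$, such that $T-\mu(u)|A$ is weakly compact.
\end{lemma}

\begin{proof}
By Lemma \ref{le41} the image of the unit ball of $A$ under $-T_1$ has a countable norm dense subset $K$. Given $\varepsilon>0$, apply Lemma \ref{le33} with $Z=M_1$, $g$ the identity map and $f=T_0|M_1$. The set $g^{-1}(A)$ is dense by the Kaplansky density theorem. If $z\in M_1\cap A$, then $f(z)=T(z)-T_1(z)$ lies in the norm closure of $A_t+K$, so (b) is impossible. Therefore (a) holds for every $\varepsilon>0$.

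By Lemma \ref{le24} there are $u_j\in A_t\otimes A_t$, equal to $0$ if $s\ne t$, such that $\loc{T_0-\mu(u_j)}\to0$. By Lemma \ref{le22} the sequence $(u_j)$ is Cauchy in the Haagerup norm. Its limit $u$ satisfies $\loc{T_0-\mu(u)}=0$.

Let $(x_n)$ be a sequence of mutually orthogonal positive contractions in $A$. The traces of their support projections tend to $0$, so $\|(T_0-\mu(u))(x_n)\|\to0$. By Lemma \ref{le41} also $\|T_1(x_n)\|\to0$. Hence $\|(T-\mu(u))(x_n)\|\to0$, and Pfitzner's theorem shows that $T-\mu(u)|A$ is weakly compact.
\end{proof}

\begin{lemma}\label{le43}
If $u\in A\hg A$ and $W\in\wc{A}$, then the operator $T=\mu(u)+W$ on $A$ satisfies $\|T\|\geq\|u\|_h$.
\end{lemma}

\begin{proof}
Since $\mu(u)$ is normal on $M$, we have $T_0=\mu(u)+W_0$, where $W_0$ is defined from $W$ as $T_0$ was from $T$. The adjoint of $W$ is weakly compact, so the functionals $\psi\circ W_0=c(\psi\circ W)$, with $\psi$ in the unit ball of $M_*$, form a relatively weakly compact subset of $M_*$. By Akemann's criterion \cite[III.5.4]{Ta}, a bounded sequence in $M$ which tends to $0$ in $\|\cdot\|_2$ tends to $0$ uniformly on such a set. Hence $\loc{W_0}=0$, and Lemma \ref{le22} gives
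$$\|u\|_h=\loc{\mu(u)}=\loc{T_0}\leq\|T\|.\qedhere$$
\end{proof}

Lemma \ref{le42} provides the decomposition in Theorem \ref{th11} when $s=t$, and the last assertion of the theorem when $s\ne t$. Lemma \ref{le43} and the inequality $\|\mu(u)\|\leq\|u\|_h$ show that $\dist(\mu(u),\wc{A})=\|\mu(u)\|=\|u\|_h$. Thus the decomposition is unique and $\mu$ maps $A\hg A$ isometrically onto $\ue{A}$. This proves Theorem \ref{th11}.

We have not been able to remove the hypothesis (H). It also remains open whether a simple infinite dimensional unital C$^*$-algebra satisfying $\bo{A}=\ue{A}+\wc{A}$ can be nuclear.

\end{document}
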